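# The 3-core of a random graph is born Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, with high probability, every non-empty 3-core in the random graph process is Hamiltonian. This is the case $k=3$ of a conjecture of Bollobás, Cooper, Fenner and Frieze, and it completes the solution of the Hamiltonicity problem for $k$-cores with $k\ge3$. We also prove that a uniformly random graph with $n$ vertices, $m$ edges and minimum degree at least 3 is Hamiltonian with high probability for every $m\ge 3n/2$. For sparse random graphs with a given degree sequence of minimum degree at least 3, we give an explicit criterion that decides Hamiltonicity outside a boundary case.

## 1. Introduction

Let $(G_i)_{i\ge0}$ be the random graph process on $n$ vertices. The *$k$-core* of a graph is its maximal subgraph of minimum degree at least $k$. Let $G^{\delta\ge k}_{n,m}$ be uniform among the graphs on $[n]$ with $m$ edges and minimum degree at least $k$.

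Bollobás, Cooper, Fenner and Frieze [3] conjectured that, for every $k\ge 3$, with high probability (whp) the $k$-core is Hamiltonian from the moment it appears. Their conjecture asks more generally for $\lfloor (k-1)/2\rfloor$ edge-disjoint Hamilton cycles, plus a perfect matching when $k$ is even. We do not treat packings here.

Krivelevich, Lubetzky and Sudakov [10] proved Hamiltonicity for $k\ge15$. Montgomery [13] proved a resilient version for large $k$. Anastos [1] proved Hamiltonicity for $k\ge4$.

For $k=3$, the graph $G^{\delta\ge3}_{n,cn}$ was shown to be Hamiltonian whp for $c\ge64$ in [3], for $c\ge10$ by Frieze [6], and for $c\ge2.66\ldots$ by Anastos and Frieze [2]. The case $c=3/2$ is the theorem of Robinson and Wormald [14] on random cubic graphs. The newborn 3-core has $c\approx1.79$, which lies in the gap. Both the gap and the 3-core problem are listed as open in Frieze's survey [7, §2.3]. We settle both.

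**Theorem 1.** *Fix $k\ge3$. Whp, for every $i$, the $k$-core of $G_i$ is empty or Hamiltonian.*

**Theorem 2.** *Fix $k\ge3$. If $kn/2\le m=m(n)\le\binom n2$, then $G^{\delta\ge k}_{n,m}$ is Hamiltonian whp.*

Let $G_{\mathbf d}$ be the uniformly random simple graph with degree sequence $\mathbf d$. For minimum degree at least 4, under tail conditions, Johansson [8] reduced its Hamiltonicity to a Tutte-type parameter. We give an explicit criterion valid down to minimum degree 3.

For a degree distribution $D$ with generating function $\phi$ and mean $\mu$, define for $t\in[0,1]$
$$h(t)=\mathbb E\min\{2,\mathrm{Bin}(D,t)\},\qquad f(t)=\frac{h'(t)}{\mu}=\frac{\phi'(1-t)+t\phi''(1-t)}{\mu},$$
$$\Phi(t)=h(t)+h(f(t))-\mu t f(t).$$
If $D\ge3$, then $\Phi(0)=\Phi(1)=2$.

**Theorem 3.** *Suppose that $\mathbf d=\mathbf d(n)$ has minimum degree at least 3, that $\sum_v d_v^r=O(n)$ for each fixed $r$, and that its empirical distribution converges to that of $D$.*

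*(a) If $\Phi>2$ on $(0,1)$, then $G_{\mathbf d}$ is Hamiltonian whp.*

*(b) If $\Phi(t)<2$ for some $t$, then whp every cycle of $G_{\mathbf d}$ misses $\Omega(n)$ vertices.*

*(c) The hypothesis of (a) holds whenever $\phi'''$ is log-concave on $(0,1)$.*

For example, (c) covers every mixture of degrees 3 and 4.

### The idea

At minimum degree 3, Pósa rotations need not expand. The second moment method of [14] does not transfer directly to irregular degrees. The problem would be much easier if the graph contained a *planted* uniformly random 2-factor. We find a 2-factor that behaves almost as if it were planted.

Pin a sparse random set $R$ of edges, each pin having weight $\varepsilon$, and choose a uniform 2-factor $F$ containing $R$. Adding two edges of $F$ to the pins costs a factor $\varepsilon^2$ and can only reduce the number of competing 2-factors. Pinned edges can then be re-paired without changing that number. After a suitable normalisation, switching *any* two edges of $F$ changes the joint probability of the graph and $F$ by a factor at most $n^{o(1)}$. This leaves enough randomness to merge the cycles of $F$.

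Pinning is similar in spirit to the resampling argument in [5]. The strategy of patching a factor using two trees of alternating paths is classical; see, for example, [4].

### Conventions and standard tools

Asymptotics are as $n\to\infty$, possibly along a subsequence. A probability is *negligible* if it is $n^{-\omega(1)}$. We write $V=[n]$ and $\mathrm{vol}(U)=\sum_{v\in U}d_v$. The numbers of edges inside $U$, and between disjoint sets $U,U'$, are $e(U)$ and $e(U,U')$. The maximum degree is $\Delta$, and $2m=\mathrm{vol}(V)$.

In the pairing model, vertex $v$ has $d_v$ points. A *pairing* is a perfect matching of the points, and we identify it with the resulting multigraph. Loops and double edges count as cycles. A *switching* replaces two pairs by two other pairs on the same four points. A uniform simple pairing gives $G_{\mathbf d}$. We use two standard facts.

* **(P1)** If $\Delta=n^{o(1)}$ and $m\ge n$, a uniform pairing is simple with probability at least $\exp(-O(\Delta^2))$ [12].
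* **(P2)** A function of a uniform pairing that changes by $O(1)$ under a switching deviates from its mean by at least $y$ with probability at most $2\exp(-\Omega(y^2/m))$. This is Azuma's inequality; see [17].

## 2. Robust graphs

Call a graph on $n$ vertices **tame** if it has at most $n^{0.1}$ cycles of length at most $\log\log n$, and $e(U)\le|U|$ whenever $|U|\le\log\log n$.

For disjoint vertex sets $S,T$ put
$$\sigma(S,T)=2|T|+\sum_{v\in S}(d_v-2)-e(S,T).$$

Let $G$ be a simple graph of minimum degree at least 3. A *barrier* is a triple $(S,T,\mathcal C)$ in which $S$, $T$ and the members of $\mathcal C$ are pairwise disjoint vertex sets, and each member of $\mathcal C$ spans a cycle and has at most $n/2$ vertices. Write
$$C=\bigcup\mathcal C,\qquad q=|\mathcal C|,\qquad W=S\cup T\cup C.$$
Let $x$ be the number of edges that leave a member of $\mathcal C$ and have no end in $S\cup T$. The *slack* of the barrier is
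$$\psi=\sigma(S,T)+x-q.$$

For $0<\beta\le1$, call $G$ **$\beta$-robust** if $\psi\ge\max\{2,\beta|T\cup C|\}$ for every barrier with $T\cup C\ne\emptyset$. If $T\cup C=\emptyset$, then automatically $\psi\ge|S|$.

Sections 2–5 prove the following reduction.

**Proposition 4.** *Fix $\beta\in(0,1]$, and suppose $3\le d_v\le\Delta=n^{o(1)}$ for all $v$. The probability that $G_{\mathbf d}$ is tame, $\beta$-robust and non-Hamiltonian is negligible.*

We first show that, in a robust graph, a partial 2-factor can be completed while respecting sparse constraints.

A *cluster at $v$* is a vertex set that contains $v$ and is connected in $G^3$, the graph joining vertices at distance at most 3 in $G$. A set $R$ of edges on $V$ is *thin at $v$* if, for every cluster $U$ at $v$, at most $\beta|U|/10$ edges of $R$ meet $U\cup N_G(U)$. In particular, no edge of $R$ then meets $v$.

**Lemma 5.** *Let $G$ be $\beta$-robust. Let $M,N,R$ be disjoint sets of its edges, with the edges of $M\cup N$ at pairwise distance at least $\ell=100/\beta$. Suppose that $F_1\subseteq E(G)\setminus N$ contains $M\cup R$ and has maximum degree at most 2, and that $R$ is thin at every vertex of $F_1$-degree less than 2. Then $G$ has a 2-factor containing $M\cup R$ and avoiding $N$.*

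*Proof.* Put $G'=G-(M\cup N\cup R)$ and $\kappa(v)=2-d_{M\cup R}(v)\ge0$. We need a spanning subgraph of $G'$ with degrees $\kappa$. For disjoint $S,T$ let
$$\sigma'(S,T)=\sum_{v\in T}\kappa(v)+\sum_{v\in S}\bigl(d_{G'}(v)-\kappa(v)\bigr)-e_{G'}(S,T).$$
A component $Q$ of $G'-S-T$ is *odd* if $\sum_{v\in Q}\kappa(v)+e_{G'}(Q,S)$ is odd. Let $\delta(S,T)$ be $\sigma'(S,T)$ minus the number of odd components.

Tutte's factor theorem [16] says that the required subgraph exists if and only if $\delta(S,T)\ge0$ for all $S,T$. Moreover, $\delta(S,T)\equiv\sum_v\kappa(v)\equiv0\pmod 2$. Suppose for a contradiction that $\delta(S,T)\le-2$, and choose such a pair with $S\cup T$ maximal.

*Step 1: a connected barrier.* Let $v\notin S\cup T$. The changes in $\sigma'$ caused by adding $v$ to $S$ and by adding $v$ to $T$ sum to $d_{G'-S-T}(v)$. If this degree is at most 1, one of the two moves does not increase $\sigma'$. That move destroys at most one odd component, so by parity it preserves $\delta\le-2$, contrary to maximality. Hence every component of $G'-S-T$ contains a cycle.

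Let $\mathcal C$ consist of the odd components with at most $n/2$ vertices. This omits at most one odd component, so
$$\sigma'(S,T)-q<0.\tag{1}$$
The left side is additive over the components of $G[W]$. Restricting to one of them, we may assume that (1) holds and that $G[W]$ is connected and non-empty. The members of $\mathcal C$ are still odd components of $G'-S-T$.

*Step 2: $R$ is thin at some $v_0\in W$.* Otherwise $F'=F_1\setminus(M\cup R)$ has degree $\kappa$ throughout $W$. Then $\sigma'(S,T)$ counts the ends in $T$ of $F'$-edges not going to $S$, plus the ends in $S$ of $(G'-F')$-edges not going to $T$. By parity, each member of $\mathcal C$ sends an $F'$-edge to $T$ or a $(G'-F')$-edge to $S$. Thus $\sigma'(S,T)\ge q$, contradicting (1).

*Step 3: many constraints meet $W$.* Let $j$ edges of $M\cup N$ and $r$ edges of $R$ meet $W$, and let $y$ be the total number of their ends in $W$. Each such edge contributes to $\sigma-\sigma'$ at most its number of ends in $S\cup T$. Every edge counted by $x$ lies in $M\cup N\cup R$ and has an end in $C$. So (1) gives
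$$1\le\psi<y\le2(j+r).\tag{2}$$

*Step 4: few constraints meet $W$.* Let $S_0$ consist of the vertices of $S$ with no neighbour in $T\cup C$. Removing $S_0$ from $S$ lowers the slack by at least $|S_0|$, so $\psi\ge\beta|T\cup C|+|S_0|$. Therefore the set
$$U=T\cup C\cup S_0\cup\{v_0\}$$
has size at most $2\psi/\beta$. It dominates the connected graph $G[W]$, so it is a cluster at $v_0$. Thinness gives $r\le\psi/5$.

Suppose $j\ge2$, and let $e$ be one of the $j$ edges. By connectivity, $W$ has a vertex at distance $3i$ from $e$ for each integer $0\le i\le\ell/10$. Hence $U$ has at least $\ell/10$ vertices at distance less than $\ell/2$ from $e$. These sets of vertices are disjoint for different $e$. So $j\le10|U|/\ell\le\psi/5$, contradicting (2).

Thus $j\le1$. Now (2) gives $\psi<2+2\psi/5$, so $\psi\le3$ and $r=0$. Applying (2) again gives $\psi=1$ and $y=2$. But $\psi=1$ forces $W$ to be a single vertex, and then $y\le1$. This is a contradiction. ∎

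## 3. A 2-factor that can be switched

Assume the hypotheses of Proposition 4. Fix an integer $A\ge100/\beta$, and put
$$g=12A+1,\qquad s=\lceil n^{0.1}\rceil.$$
A cycle is *short* if it has length at most $g$.

A *frame* is a partial pairing $E$ consisting of $s^2$ single edges and at most $n^{0.1}$ cycles with lengths in $[3,g]$, all vertex-disjoint. Fix a frame and a set $M$ of $s$ of its single edges. Let $N$ consist of the other single edges and one edge from each cycle of $E$. Let $V_E$ be the set of vertices met by $E$, so that $|V_E|\le n^{0.3}$.

We use the following terminology.

* $\mathcal P$ is the set of pairings containing $E$.
* $\Omega$ is the set of $P\in\mathcal P$ whose short cycles all lie in $E$. These pairings are simple.
* $P\in\Omega$ is *good* if it is tame and $\beta$-robust, and the components of $E$ are at pairwise distance greater than $g$ in $P$.
* A *factor* of $P\in\mathcal P$ is a 2-regular spanning sub-multigraph containing $M$ and avoiding $N$.
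* A cycle of a factor is *stray* if it has no edge of $M$.

**Proposition 6.** *For large $n$, uniformly in $E$ and $M$, at most $n^{-A/5}|\Omega|$ good pairings fail to have a factor without stray cycles.*

We prove this in Section 4. We may assume that a good pairing exists. The next lemma is the main step.

**Lemma 7.** *There are $K=n^{o(1)}$ and positive weights $w(P,F)$, defined for all $P\in\mathcal P$ and all factors $F$ of $P$, such that:*

*(i) the total weight is at most $2|\Omega|$;*

*(ii) $\sum_F w(P,F)=1$ for every good $P$;*

*(iii) switching two edges of $F\setminus E$, in both $P$ and $F$, changes $w(P,F)$ by a factor at most $K$.*

*Proof.* Put $\xi=\beta/10$, and define $\varepsilon\in(0,1)$ by
$$(2e\Delta^2\varepsilon/\xi)^{\xi}=1/(3e\Delta^3).$$
Then $1/\varepsilon=n^{o(1)}$.

*Step 1: pins.* For $R\subseteq P\setminus E$, let $Z(P,R)$ be the number of factors of $P$ containing $R$. Call $R$ *feasible* for $P$ if $Z(P,R)>0$. Define
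$$X(P,F)=\sum_{R\subseteq F\setminus E}\frac{\varepsilon^{|R|}}{Z(P,R)},\qquad Y(P)=\sum_F X(P,F)=\sum_{R\text{ feasible}}\varepsilon^{|R|}.$$

Let $(P',F')$ arise by switching $e_1,e_2\in F\setminus E$ to $e_1',e_2'$. For $R\subseteq F\setminus E$, put
$$R'=(R\setminus\{e_1,e_2\})\cup\{e_1',e_2'\}.$$
The switching is a bijection between the factors of $P$ containing $R\cup\{e_1,e_2\}$ and the factors of $P'$ containing $R'$. Hence $Z(P',R')\le Z(P,R)$. The map $R\mapsto R'$ is four-to-one, and $|R'|\le|R|+2$. Therefore
$$X(P',F')\ge\tfrac14\varepsilon^2X(P,F).\tag{3}$$

*Step 2: the normaliser.* If $P$ is good, Lemma 5 with $F_1=M$ and $R=\emptyset$ gives $Y(P)\ge1$. We claim that also
$$Y(P)\ge4^{-|P_1\setminus P|}\,Y(P_1)\qquad\text{for good }P\text{ and all }P_1\in\mathcal P.\tag{4}$$

Assume $Y(P_1)>0$, and choose a feasible set $R$ for $P_1$ with probability $\varepsilon^{|R|}/Y(P_1)$. Subsets of feasible sets are feasible. So, given the status of any other edges, an edge belongs to $R$ with probability at most $\varepsilon$. Thus $R$ is stochastically dominated by a set $R^*$ that contains each edge of $P_1$ independently with probability $\varepsilon$.

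Define clusters and thinness with respect to the graph $P$. There are at most $(e\Delta^3)^u$ clusters of size $u$ at a given vertex. For each of them, at most $2\Delta^2u$ edges of $P_1$ meet the cluster or its neighbourhood. So $R^*$ fails to be thin at a given vertex with probability at most
$$\sum_{u\ge1}(e\Delta^3)^u(2e\Delta^2\varepsilon/\xi)^{\xi u}=\sum_{u\ge1}3^{-u}=\tfrac12.$$
Thinness is a decreasing property. By domination and Harris's inequality, with probability at least $4^{-|P_1\setminus P|}$ the set $R$ is thin at every end of every edge of $P_1\setminus P$.

Such a set $R$ lies in $P$. Take a factor of $P_1$ containing $R$, and let $F_1$ be its intersection with $P$. Lemma 5 then shows that $R$ is feasible for $P$. This proves (4).

For all $P\in\mathcal P$, now put
$$\widetilde Y(P)=\max_{P_1\in\mathcal P}4^{-|P_1\setminus P|}\,Y(P_1)>0.$$
Then $\widetilde Y\ge Y$, with equality on good pairings by (4). A switching changes $\widetilde Y$ by a factor at most 16.

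*Step 3: extra short cycles.* Let $b(P)$ be the least size of a set $B\subseteq P\setminus E$ that meets every short cycle not contained in $E$. A switching within $\mathcal P$ changes $b$ by at most 2. Let $n_j$ count the $P\in\mathcal P$ with $b(P)=j$, so that $n_0=|\Omega|$ and $n_{-1}=0$.

Suppose $b(P)=j\ge1$. Take a minimum set $B$ and an edge $e_1\in B$. By minimality, $e_1$ lies on a short cycle. Switch $e_1$ with any of the at least $m/2$ edges $e_2\in P\setminus E$ at distance greater than $g$ from it, obtaining $P'$.

A short cycle of $P'$ that uses a new edge must use both new edges. It then contains a path that forms a short cycle with $e_2$ in $P$. So if $e_2\notin B$, the set $B\setminus\{e_1\}$ works for $P'$. If $e_2\in B$, we may replace $e_1,e_2$ in $B$ by one new edge. In either case $b(P')\in\{j-2,j-1\}$.

Given $P'$, the pairing $P$ is determined by the two points of $e_1$, whose vertices are at distance less than $g$ in $P'$. There are at most $2m\Delta^{g+1}$ choices for these points. Hence
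$$n_j\le4\Delta^{g+1}(n_{j-1}+n_{j-2}),$$
and by induction $n_j\le(8\Delta^{g+1})^j n_0$. With $\theta=1/(16\Delta^{g+1})$, this gives $\sum_{P\in\mathcal P}\theta^{b(P)}\le2|\Omega|$.

Finally, set
$$w(P,F)=\theta^{b(P)}X(P,F)/\widetilde Y(P).$$
Properties (i) and (ii) follow from Steps 2 and 3. Since switchings are reversible, (3) gives (iii) with $K=64\varepsilon^{-2}\theta^{-2}$. ∎

## 4. Removing stray cycles: proof of Proposition 6

Choose $(P,F)$ with probability proportional to $w$. By Lemma 7(i) and (ii), it suffices to show that
$$\Pr(P\text{ is good and all its factors have stray cycles})\le\tfrac12n^{-A/5}.\tag{5}$$

Condition on $H=P\setminus F$. We may assume that $H$ has no loops, since otherwise $P$ is not good. Now $F\cap E$ is a fixed union of disjoint paths, and $F\setminus E$ is a random perfect matching of a fixed set of points.

Suppose some pairs of this matching have been revealed and $u$ points remain. By Lemma 7(iii), a given remaining point is paired with any other given remaining point with conditional probability between $1/(K(u-1))$ and $K/(u-1)$.

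### 4.1 The shape of the factor

Call $F$ *suitable* if the following hold.

1. It has at most $K\log^2n$ cycles.
2. Every component of $F-M$ has at most $n^{0.91}$ vertices.
3. Every stray cycle contains a path with $12A$ vertices, all outside $V_E$.

Property 1 fails with negligible probability. Indeed, reveal the pairs one at a time. At each step just one partner of the chosen point closes a cycle, so
$$\mathbb E\,2^{\#\text{cycles}}\le\prod_{i\le n}\Bigl(1+\frac K{2i-1}\Bigr)\le e^{K(1+\log n)}.$$
Now apply Markov's inequality.

For property 2, start at any point of $F\setminus E$ and follow $F$, revealing pairs, until the walk closes or reaches an end of an edge of $M$. Each step stops the walk with probability at least $s/(2Kn)=n^{-0.9-o(1)}$, and passes through at most $g$ vertices. A union bound over starting points shows that property 2 fails with negligible probability.

Property 3 holds whenever $P$ is good. A stray cycle avoids $N$ and so is not short. This suffices if the cycle misses $V_E$. Otherwise it has a stretch of edges outside $E$ whose ends, possibly equal, lie in $V_E$ and whose interior avoids $V_E$. If the stretch had fewer than $g$ edges, its ends would lie in one component of $E$. If that component is an edge, we get a short cycle not in $E$. If it is a cycle, we contradict tameness. So the stretch has at least $g-1=12A$ interior vertices.

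### 4.2 Positions and probes

Order the two points of $F$ at each vertex. The permutations of $V$ fixing $V_E$ pointwise then act on the possible factors $F$, and they preserve suitability.

Condition on the orbit of a suitable factor $F_0$. We can generate $F$ as $\pi F_0$, where the permutation $\pi$ has probability proportional to $w(H\cup\pi F_0,\pi F_0)$. We call the vertices of $F_0$ *positions*, so that $\pi$ assigns a vertex to each position.

Transposing two vertices amounts to at most two switchings. So, given any revealed values of $\pi$, a further value of $\pi$ or of $\pi^{-1}$ is uniform on its possible values up to a factor $K^2$.

A position $p$ is *exposed* if $\pi(p)$ is known. Initially the exposed positions are those in $V_E$. Since $d_v\ge3$, we can fix an $H$-neighbour $v^+$ of each $v\notin V_E$.

To *probe* an unexposed position $p$, reveal $v=\pi(p)$. If $v^+$ occupies an exposed position, the probe is *void*. Otherwise reveal $\pi^{-1}(v^+)$, which we call the *target*. Thus a probe that is not void finds an edge of $H\setminus E$ joining $p$ to its target.

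We shall make at most $n^{0.6+o(1)}$ probes. Each vertex equals $v^+$ for at most $\Delta$ vertices $v$. Consequently, conditionally on the past:

* a probe is void with probability at most $n^{-0.3}$;
* its target is any given position with probability at most $n^{-1+o(1)}$;
* its target is any given unexposed position other than $p$ with probability at least $n^{-1-o(1)}$.

The *colour* of a position is its component in $F_0-M$. We treat the stray cycles one at a time and maintain a set of $n^{o(1)}$ *banned* colours. Initially these are the stray cycles. Every other colour is a path with both ends in $V(M)$.

### 4.3 One attempt

Let $uv$ be an edge of a stray cycle of $F_0$ with both ends unexposed. We describe an attempt to remove this cycle that fails with conditional probability at most $n^{-0.08}$.

Take two complete binary trees, of depths $\lceil0.5\log_2n\rceil$ and $\lceil0.6\log_2n\rceil$. Label their roots $u$ and $v$. Process the internal nodes, parents before children. If a node has a label that is unexposed, probe that label. If this gives a target $y$, label the node's children with the two $F_0$-neighbours of $y$. In all other cases the children stay unlabelled.

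A target is *crowded* if it is within $F_0$-distance 2 of a position exposed before this attempt, or of the target of another node of the trees.

Consider an uncrowded target of unbanned colour. It is an interior vertex of a path of $F_0-M$, so the two labels it produces are distinct. No other node has either label, and neither is a target. Each therefore stays unexposed until its own node is probed.

Let $a$ be a leaf of the first tree and $b$ a leaf of the second. Call $(a,b)$ *valid* if all proper ancestors of $a$ and $b$ have uncrowded targets, and these targets have distinct unbanned colours.

There are $O(\log n)$ such ancestors. If $(a,b)$ is not valid, then by the observation above one of them is probed and one of the following occurs:

* the probe is void;
* its target is crowded;
* its target has a banned colour, or the colour of another ancestor's target.

For a given node, the first two events have probability $O(n^{-0.3})$. Here, to bound the chance that two targets are close, condition on the earlier one. By property 2, the third event has probability at most $n^{-0.09+o(1)}$.

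By Markov's inequality, with probability $1-n^{-0.09+o(1)}$ at least half of the pairs are valid. Suppose this holds. Leaves in valid pairs have distinct unexposed labels, and at least $n^{0.5}/3$ leaves $a$ have at least $n^{0.6}/4$ valid partners each.

Probe the labels of these leaves $a$ in turn, skipping any that have become exposed. Declare success, and stop, when a target is the label of a valid partner $b$ of the current leaf. Each probe exposes at most two positions, so at least $n^{0.5}/6$ probes are available. Each succeeds with conditional probability at least $n^{-0.4-o(1)}$. Thus success follows except with negligible probability, proving the claimed bound.

On success, the two root-to-leaf branches, the last $H$-edge and $uv$ form a cycle alternating between $F_0$-edges and $H$-edges. Replace its $F_0$-edges by its $H$-edges.

This opens the stray cycle at $uv$ and cuts $O(\log n)$ distinct paths of $F_0-M$, each once. Every resulting half-path has one end in $V(M)$ and receives one new edge at its other end. The opened cycle is joined to two half-paths, and the other half-paths are joined in pairs. So the stray cycle disappears and no new stray cycle is formed.

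We now ban the colours used. Later attempts are still performed in $F_0$. Their modifications involve other colours, so all modifications can be carried out together.

### 4.4 All cycles

By property 3, we can designate in advance $6A$ disjoint edges outside $V_E$ on each stray cycle. For each cycle, go through its designated edges in turn, making an attempt whenever both ends are unexposed, until an attempt succeeds. By property 1, this respects the stated bounds on probes and banned colours.

An end of a designated edge can be exposed before its turn only if some target lies within $F_0$-distance 1 of it. Each probe has probability $n^{-1+o(1)}$ of producing such a target. So the probability of at least $A$ such targets is at most $n^{-0.39A}$.

Each such target affects at most three designated edges. If there are fewer than $A$ of them, every cycle has at least $3A$ attempts available. The probability that some stray cycle is not removed is therefore at most
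$$n^{-0.39A}+n^{o(1)}\,n^{-0.24A}=o(n^{-A/5}).$$

If all stray cycles are removed, the image under $\pi$ of the modified $F_0$ is a factor of $P$ without stray cycles. Together with §4.1, this proves (5). ∎

## 5. Closing a Hamilton cycle: proof of Proposition 4

Let $P$ be a uniform simple pairing. Choose disjoint sets $M_1,\dots,M_s$, each of $s$ edges of $P$, uniformly at random. Let $\Gamma$ be the union of the short cycles of $P$.

Let $\mathcal G$ be the event that $P$ is tame and $\beta$-robust, and that the chosen edges are at distance greater than $g$ from each other and from $\Gamma$. Given any tame, $\beta$-robust $P$, the event $\mathcal G$ has probability at least $1-n^{-0.6+o(1)}\ge1/2$. So it suffices to bound the probability that $\mathcal G$ holds and $P$ is not Hamiltonian.

In a tame graph, distinct short cycles are at distance greater than $g$. Condition on values of $\Gamma,M_1,\dots,M_s$ compatible with $\mathcal G$. Their union $E$ is a frame, $P$ is uniform on the corresponding set $\Omega$, and $\mathcal G$ is the event that $P$ is good.

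Put $P^-=P\setminus\bigcup_iM_i$. Let $\mathcal A_i$ be the event that $P^-$ contains $s$ disjoint paths that cover $V$ and whose ends are the $2s$ vertices of $M_i$. Proposition 6 with $M=M_i$ gives
$$\Pr(\mathcal G\setminus\mathcal A_i)\le n^{-A/5}.$$

Now condition instead on $P^-$ and on the set of points covered by each $M_i$. Suppose these data are compatible with $\mathcal G\cap\bigcap_i\mathcal A_i$. The points then belong to distinct vertices that are pairwise non-adjacent in $P^-$, so every way of matching them gives a simple graph. Hence the $M_i$ are independent uniform perfect matchings of their point sets.

For each $i$, fix paths witnessing $\mathcal A_i$, using only the conditioned data. The matching $M_i$ joins these paths into a Hamilton cycle with probability
$$\prod_{j=2}^s\frac{2j-2}{2j-1}\ge\prod_{j=2}^s\sqrt{\frac{2j-3}{2j-1}}\ge\frac1{\sqrt{2s}}.$$
The probability in Proposition 4 is therefore at most $2\bigl(sn^{-A/5}+e^{-\sqrt{s/2}}\bigr)$. Since $A$ is arbitrarily large, it is negligible. ∎

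## 6. Random graphs are robust

Write $\bar d=2m/n$. Call $\mathbf d$ *admissible* if its minimum degree is at least 3, $\bar d\le\log^2n$, and $\sum_vd_v^r=O(n\bar d^{\,r})$ for each fixed $r$. This implies $\Delta=n^{o(1)}$.

**Proposition 8.** *If $\mathbf d$ is admissible, then $G_{\mathbf d}$ is tame whp. Suppose in addition that one of the following holds:*

*(I) $\bar d=O(1)$, and the empirical degree distribution converges to a distribution with $\Phi>2$ on $(0,1)$;*

*(II) $\bar d\to\infty$, and only $o(n\bar d^{-200})$ vertices have degree less than $\bar d/2$.*

*Then, for some fixed $\beta>0$, the probability that $G_{\mathbf d}$ is tame but not $\beta$-robust is negligible.*

### 6.1 Tameness and small barriers

In a uniform simple pairing, any $j\le m/4$ prescribed pairs are present with probability at most $m^{-j}$. To see this, condition on some of the pairs, and switch the next one with an unconditioned edge at distance at least 2 from it. There are at least $m$ such switchings. They preserve simplicity, and the result determines the original pairing.

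So the expected number of $j$-cycles is at most $(\sum_vd_v^2/m)^j$. A graph with more edges than vertices contains, for some $j$, a subgraph of maximum degree at most 4 consisting of a $j$-vertex path and two further edges. The expected number of these is at most $j^4(\sum_vd_v^4)^jm^{-j-1}$. Summed over $j\le\log\log n$, the two bounds are $n^{o(1)}$ and $n^{-1+o(1)}$. Thus $G_{\mathbf d}$ is tame whp.

From now on we assume tameness and discard events of negligible probability. By (P1), these include all events of probability $e^{-\Omega(n)}$ in the unconditioned pairing model.

For $|U|=u$, Hölder's inequality gives $\mathrm{vol}(U)=O(\bar d u(n/u)^{0.001})$. Hence there is a constant $c_1$ such that, for $j\le m/4$,
$$\Pr\bigl(\exists U:\ |U|=u,\ e(U)\ge j\bigr)\le\Bigl(\frac{en}u\Bigr)^u\Bigl(\frac{c_1\bar du}{j}\Bigl(\frac un\Bigr)^{0.998}\Bigr)^j.\tag{6}$$

Let $u_0=c_0n\bar d^{-200}$ for a small constant $c_0>0$. For $u\le u_0$ and $j=\lceil1.02u\rceil$, the bound (6) is at most $\bigl(O(\bar d^{\,2})(u/n)^{0.01}\bigr)^u$. Its sum over $\log\log n<u\le u_0$ is negligible. Tameness covers smaller sets, so we may assume
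$$e(U)\le1.02|U|\qquad\text{whenever }|U|\le u_0.\tag{7}$$

Consider a barrier with $|W|\le u_0$ and $T\cup C\neq\emptyset$. For $v\in S$, let $t_v$ and $c_v$ be its numbers of neighbours in $T$ and in $C$. Put
$$S_2=\{v\in S:t_v+c_v\ge2\},\qquad y=\sum_{v\in S_2}(t_v+c_v-1)\ge|S_2|.$$
Since $d_v\ge3$,
$$\sigma(S,T)\ge2|T|+\sum_{v\in S}(1-t_v)\ge2|T|+e(S,C)-y.\tag{8}$$
Applying (7) to $T\cup C\cup S_2$ gives $e(C)+e(C,T)+0.98y\le1.02|T\cup C|$. Therefore
$$e(C)+e(C,T)+y\le1.05|T\cup C|.$$
Counting the edges that meet $C$ gives
$$e(C)+e(C,T)+e(C,S)+x\ge3|C|-e(C)\ge1.98|C|.$$
Combining these inequalities with $q\le|C|/3$, we obtain
$$\psi\ge0.95|T|+0.59|C|.$$

As $\psi$ is an integer, it is at least 2, unless $|T|=1$ and $C=\emptyset$. In that case the first inequality in (8) gives $\psi\ge2$.

It remains to prove that $\psi=\Omega(|W|)$ when $|W|>u_0$. We use two observations.

* Tameness gives $q\le n^{0.1}+n/\log\log n=o(n)$.
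* If $0<\gamma\le1$ and $|C|\ge\gamma n/4$, then some union of members of $\mathcal C$ has size in $[\gamma n/4,n/2]$. Either one member is large enough, or we can add members one at a time.

### 6.2 Large barriers in case (II)

By (6), for a small constant $\gamma>0$ we may assume that $e(U)\le\bar d|U|/50$ whenever $u_0<|U|\le\gamma n$.

We may also assume that any two disjoint sets of size at least $\gamma n/100$ are joined by more than $4n$ edges. Indeed, both sets have volume $\Omega(m)$, so (P2) bounds the total failure probability by $4^ne^{-\Omega(m)}$.

Let $S^-$ consist of the vertices of $S$ with at most two neighbours outside $T$. Then
$$\psi\ge|S|+|T|-3|S^-|+x-q\ge|W|+x-3|S^-\cup C|.\tag{9}$$

Suppose that $u_0<|W|\le\gamma n$ and $\psi<|W|/2$. Then $|S^-\cup C|>|W|/6$ and $x\le 4|W|$. It follows that
$$\bigl(\tfrac1{12}-o(1)\bigr)\bar d|W|\le\mathrm{vol}(S^-\cup C)\le2e(W)+2|S^-|+x\le(\bar d/25+6)|W|,$$
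which is a contradiction.

Now suppose $|W|>\gamma n$. Since $e(S^-)\le n$, splitting $S^-$ into halves shows that $|S^-|\le\gamma n/40$. If $|S\cup T|\ge\gamma n/4$, the first inequality in (9) gives $\psi=\Omega(n)$.

Otherwise, take a union $U$ of members of $\mathcal C$ with size in $[\gamma n/4,n/2]$. Then $x\ge e(U,V\setminus(U\cup S\cup T))>4n$, and again $\psi=\Omega(n)$. This completes case (II).

### 6.3 Large barriers in case (I)

We first show that the graph has no large sparse cut and no large, nearly isolated, nearly bipartite piece.

**Lemma 9.** *For every $\rho>0$ there is $\alpha>0$ such that, except with probability $e^{-\Omega(n)}$:*

*(a) at least $\alpha n$ edges leave every set $U$ with $\rho n\le|U|\le n/2$;*

*(b) $\mathrm{vol}(S\cup T)-2e(S,T)\ge\alpha n$ for all disjoint $S,T$ with $\mathrm{vol}(S\cup T)\ge\rho n$.*

*Proof.* Work in the pairing model. A violation gives a partition $(U,V\setminus U,\emptyset)$ or $(S,T,V\setminus(S\cup T))$ in which all but at most $2\alpha n$ points follow a prescribed pattern. In this pattern, points of $S$ are paired with points of $T$, and all other points are paired within their own class.

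Let the three classes have volumes $2mz_1,2mz_2,2mz_3$, and put $\mathcal H=-\sum_i z_i\log z_i$. For $\alpha\le\rho/2$, two classes have volume at least $\rho n/4$. So $\mathcal H$ is bounded below by a positive constant independent of $\alpha$.

Choose the exceptional points and treat them as a fourth class. If the four classes have $m_1,\dots,m_4$ points, then at most $\prod_i\sqrt{m_i!}$ pairings follow the pattern. The total number of pairings is at least $\sqrt{(2m-1)!}$. By Stirling's formula, a given partition is therefore a violation with probability at most $\exp(-m\mathcal H+\zeta n)$ for large $n$, where $\zeta\to0$ as $\alpha\to0$.

Since $d_v\ge3$, we have $\prod_v\sum_iz_i^{d_v/3}\le1$. Each partition with the given volumes contributes $e^{-2m\mathcal H/3}$ to the expansion of this product. So there are at most $e^{2m\mathcal H/3}$ such partitions. Taking $\alpha$ small and summing over the polynomially many volume vectors proves the lemma. ∎

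Let $\nu(G)$ be the largest number of edges in a subgraph of $G$ with maximum degree at most 2. We use the following result.

**Theorem (Salez [15, Theorem 1], with $b=2$).** *Suppose a sequence of graphs of bounded average degree converges locally to the unimodular Galton–Watson tree with degree distribution $D$. Then*
$$2\nu(G)/|V(G)|\to\min_{[0,1]}\Phi.$$
*Every minimiser $t$ satisfies $f(f(t))=t$.*

This form follows from the one in [15] by the identity $h(t)=2\Pr(\mathrm{Bin}(D,t)\ge3)+\mu tf(t)$. In case (I), the pairing model converges locally in probability to this tree. Its loops and multiple edges have bounded expected number and do not affect the limit.

Put $\mathrm{def}(G)=2|V(G)|-2\nu(G)$. A subgraph of maximum degree at most 2 has total degree at most $2|T|+\mathrm{vol}(S)-e(S,T)$ on $S$. Hence every multigraph satisfies
$$\sigma(S,T)\ge-\mathrm{def}(G).\tag{10}$$
Applied directly, Salez's theorem gives only $\sigma\ge-o(n)$. We gain a linear margin by perturbing the graph.

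**Lemma 10.** *For every $\rho>0$ there is $\alpha'>0$ such that, except with probability $e^{-\Omega(n)}$, all disjoint $S,T$ with $\mathrm{vol}(S\cup T)\ge\rho n$ satisfy $\sigma(S,T)\ge\alpha'n$.*

*Proof.* Let $P$ be a uniform pairing and let $\eta>0$ be a small constant. Define two random graphs.

* $P^{(1)}$: delete each edge independently with probability $\eta$.
* $P^{(2)}$: independently for each edge, subdivide it $j\ge0$ times with probability $(1-\eta)\eta^j$.

Both have unimodular Galton–Watson local limits. The first has degree distribution $\mathrm{Bin}(D,1-\eta)$. The second has the distribution obtained from that of $D$ by adding mass $\mu\eta/(2-2\eta)$ at 2 and normalising.

Use the subscript $\eta$ for the quantities associated with either distribution. As $\eta\to0$, we have $\Phi_\eta\to\Phi$ uniformly. Since $D\ge3$, we also have
$$h_\eta(1)=2-O(\eta^2),\qquad f_\eta(0)=1,\qquad f_\eta(1)=O(\eta),\qquad|f_\eta'(t)|=O(t).\tag{11}$$

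Let $t$ minimise $\Phi_\eta$, and put $u=f_\eta(t)$, so that $t=f_\eta(u)$. The minimum value $h_\eta(t)+h_\eta(u)-\mu_\eta tu$ is symmetric in $t$ and $u$, so we may assume $t\le u$.

The minimum is at most $\Phi_\eta(0)\le2$, while $\Phi>2$ on $(0,1)$. So $t$ and $u$ approach $\{0,1\}$ as $\eta\to0$. By (11) they cannot both be near 1, and hence $t\to0$. Moreover, (11) gives $1-u=O(t^2)$ and $t=f_\eta(u)=O(\eta+t^2)$. Thus $t=O(\eta)$.

Concavity of $h_\eta$ gives $h_\eta(t)\ge th_\eta'(t)=\mu_\eta tu$. Therefore
$$\min\Phi_\eta\ge h_\eta(u)=2-O(\eta^2).$$

Let $\Psi_i(P)=\mathbb E[\mathrm{def}(P^{(i)})\mid P]$. By Salez's theorem, $\mathbb E\Psi_i\le(c_2\eta^2+o(1))n$, where $c_2>0$ is independent of $\eta$. Coupling the perturbations shows that a switching changes $\Psi_i$ by $O(1)$. So by (P2), except with probability $e^{-\Omega(n)}$, we have $\Psi_1,\Psi_2\le2c_2\eta^2n$.

Fix such a pairing $P$ that also satisfies Lemma 9(b). For $S,T$ as in the statement, put
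$$y_S=\mathrm{vol}(S)-e(S,T),\qquad y_T=\mathrm{vol}(T)-e(S,T).$$
Then $y_S+y_T\ge\alpha n$.

Passing to $P^{(1)}$ decreases $\sigma(S,T)$ by $\eta y_S$ in expectation. Passing to $P^{(2)}$, and adding all new vertices to $S$, decreases it by $\eta y_T$ in expectation. Applying (10) in the perturbed graphs gives
$$\sigma(S,T)\ge\eta\max\{y_S,y_T\}-2c_2\eta^2n\ge(\eta\alpha/2-2c_2\eta^2)n.$$
For small enough $\eta$, this proves the lemma. ∎

We can now finish case (I). Choose a constant $\gamma\in(0,1)$ with $\gamma n\le u_0$. Let $\alpha$ be given by Lemma 9(a) for $\rho=\gamma/4$, and put $\rho_1=\min\{\gamma,\alpha\}/4$. Consider a barrier with $|W|>\gamma n$.

If $\mathrm{vol}(S\cup T)\ge\rho_1n$, then Lemma 10 and $q=o(n)$ give $\psi=\Omega(n)$.

Otherwise, some union of members of $\mathcal C$ has size in $[\gamma n/4,n/2]$. Lemma 9(a) then gives $x\ge(\alpha-\rho_1)n$, while $\sigma(S,T)\ge-\rho_1n$. Again $\psi=\Omega(n)$. This proves Proposition 8. ∎

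## 7. Proofs of the main theorems

### Proof of Theorem 3

Part (a) follows from Propositions 4 and 8. Part (b) follows from Salez's theorem, because a cycle has at most $\nu(G_{\mathbf d})$ vertices.

For (c), we use the Schwarzian derivative $\mathcal Sf=L''-\frac12(L')^2$, where $L=\log|f'|$. Since $f'(t)=-t\phi'''(1-t)/\mu$, log-concavity of $\phi'''$ gives $L''<0$. Hence $\mathcal Sf<0$ on $(0,1)$.

The map $f$ is a decreasing bijection of $[0,1]$. For $G=f\circ f$, the chain rule gives
$$\mathcal SG=\bigl((\mathcal Sf)\circ f\bigr)(f')^2+\mathcal Sf<0.$$
As $\bigl((G')^{-1/2}\bigr)''=-\frac12(G')^{-1/2}\,\mathcal SG$, the function $(G')^{-1/2}$ is strictly convex. So $G'=1$ has at most two solutions in $(0,1)$. Since $G$ fixes 0 and 1, Rolle's theorem shows that it has at most one fixed point in $(0,1)$.

Now
$$\Phi'(t)=\mu f'(t)\bigl(G(t)-t\bigr).$$
This has at most one zero in $(0,1)$. It is positive near 0, because $G(t)=O(t^2)$. Together with $\Phi(0)=\Phi(1)=2$, this gives $\Phi>2$ on $(0,1)$. ∎

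### Conditioning on the minimum degree

**Lemma 11.** *Fix $k\ge3$. Uniformly for $kn\le2m\le n\log^2n$, the graph $G^{\delta\ge k}_{n,m}$ is tame whp, and the probability that it is tame and non-Hamiltonian is negligible.*

*Proof.* Let $D_\lambda$ be a Poisson($\lambda$) variable conditioned to be at least $k$, with $D_0=k$. Choose $\lambda$ so that $\mathbb ED_\lambda=\bar d$. In the stochastic order, $D_\lambda$ lies between $\mathrm{Po}(\lambda)$ and $k+\mathrm{Po}(\lambda)$. In particular, $\lambda\le\bar d\le\lambda+k$.

The number of simple graphs with degrees $\mathbf d$ is $(2m-1)!!\,\Pr_{\mathbf d}(\text{simple})/\prod_vd_v!$. So the degree sequence of $G^{\delta\ge k}_{n,m}$ has the law of $n$ independent copies of $D_\lambda$, conditioned to have sum $2m$ and then reweighted by $\Pr_{\mathbf d}(\text{simple})$.

The sum of the independent copies has a log-concave distribution with integer mean $2m$. Its entropy is at most $1+\log(2m+1)$, by comparison with a geometric distribution. Jensen's inequality, applied to the logarithm of its mass function, shows that the sum equals $2m$ with probability at least $1/(e(2m+1))$.

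Given this event, all degrees are at most $\log^3n$ with probability at least $1/2$. By (P1), conditioning and reweighting together therefore multiply probabilities by at most $\exp(O(\log^6n))$.

Poisson tail bounds and Hoeffding's inequality now show that, except with negligible probability,
$$\Delta\le\log^8n,\qquad\bigl|\,|\{v:d_v=j\}|-n\Pr(D_\lambda=j)\bigr|\le n^{2/3}\quad\text{for all }j.\tag{12}$$
Sequences satisfying (12) are admissible, so tameness follows from Proposition 8.

If the second assertion failed, there would be a constant $B$ and infinitely many $n$ with a sequence satisfying (12) for which $G_{\mathbf d}$ is tame and non-Hamiltonian with probability at least $n^{-B}$. Pass to a subsequence along which $\lambda\to\lambda_0\in[0,\infty]$.

If $\lambda_0=\infty$, at most $ne^{-\Omega(\bar d)}+n^{0.7}$ vertices have degree below $\bar d/2$. So case (II) of Proposition 8 holds.

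If $\lambda_0<\infty$, the limiting distribution is $D_{\lambda_0}$, and $\phi'''(z)$ is proportional to
$$\begin{cases}z^{k-3}&\text{if }\lambda_0=0,\\ e^{\lambda_0z}&\text{if }\lambda_0>0,\ k=3,\\ e^{\lambda_0z}\int_0^{\lambda_0z}y^{k-4}e^{-y}\,dy&\text{if }\lambda_0>0,\ k\ge4.\end{cases}$$
Each of these is log-concave. For the last, recall that the distribution function of a log-concave density is log-concave. By Theorem 3(c), case (I) holds.

In both cases, Propositions 4 and 8 give a contradiction. ∎

### Proof of Theorem 2

For $2m\le n\log^2n$, apply Lemma 11. For larger $m$, the unconditioned random graph with $m$ edges whp has minimum degree at least $k$ and is Hamiltonian [9]. ∎

### Proof of Theorem 1

Put $i^*=\lceil n\log n\rceil$. Whp $G_{i^*}$ has minimum degree at least $k$ and is Hamiltonian [9]. This settles all $i\ge i^*$.

By a theorem of Łuczak [11], stated in this form in [13, Theorem 7.2], whp every non-empty $k$-core in the process has at least $n/5000$ vertices.

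The first moment count at the start of §6.1, now with edge probability $O(\log n/n)$, shows that whp $G_{i^*}$ has at most $n^{0.05}$ cycles of length at most $\log\log n$, and no set of at most $\log\log n$ vertices spanning more edges than vertices. These properties pass to subgraphs. So whp every non-empty $k$-core with $i\le i^*$ is tame.

Fix $i\le i^*$, and condition on the vertex set and the number of edges of the $k$-core of $G_i$. Suppose it has $n'\ge n/5000$ vertices and $m'$ edges. The core is then distributed as $G^{\delta\ge k}_{n',m'}$, because replacing it by any other such graph on the same vertices leaves the vertex set of the core unchanged. Also $2m'\le n'\log^2n'$ for large $n$.

By Lemma 11, the probability that this core is tame and non-Hamiltonian is negligible, uniformly in the conditioning. A union bound over $i\le i^*$ completes the proof. ∎
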